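\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\C{{\mathbb C}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\P{{\mathbb P}}
\def\O{{\mathcal O}}\def\E{{\mathcal E}}\def\LL{{\mathcal L}}
\def\K{{\mathcal K}}\def\W{{\mathcal W}}
\def\bi{{\mathbf i}}\def\bJ{{\mathbf J}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[The Gromov width of moduli of flat connections]{The Gromov width of moduli spaces of flat $SU(r)$-connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
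We compute the Gromov width of the moduli space of flat $SU(r)$-connections on a surface of genus $g\geq2$ with generic holonomies $\exp(\lambda^1),\ldots,\exp(\lambda^s)$ around the punctures. It equals
$$\min\{\,|\langle\alpha^\vee,\lambda^j\rangle|:\ \alpha^\vee\text{ an affine coroot},\ \langle\alpha^\vee,\lambda^j\rangle\neq0\,\}.$$
This is the loop group analogue of the Karshon--Tolman formula for coadjoint orbits. We prove it in every rank and every genus $g\geq 2$ when one holonomy is regular. For $g\geq r^2+r/2$ we prove it for all generic holonomies, which includes the Atiyah--Bott spaces of closed surfaces. The weights need not be rational. The lower bound comes from an exact computation of the Seshadri constant at a general point, using theta divisors and a Lefschetz theorem for Quot schemes.
\end{abstract}

\maketitle

\section{Introduction}

Write $B^{2N}_a\subset\C^N$ for the standard symplectic ball $\{\pi|z|^2<a\}$ of {\bf capacity} $a$. The {\bf Gromov width} $w(M,\omega)$ of a symplectic $2N$-manifold is the supremum of the capacities of the balls that embed symplectically in it.

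For a coadjoint orbit of a compact Lie group through $\lambda$, the width is the least nonzero value of $|\langle\alpha^\vee,\lambda\rangle|$ on coroots. This formula goes back to Karshon and Tolman \cite{KT}. The general upper bound is due to Caviedes Castro \cite{Ca}. Halacheva and Pabiniak \cite{HP} proved the lower bound for regular rational orbits of $Sp(n)$, and the remaining cases were settled in \cite{FLP,AHLL,HL}.

Here we pass from compact groups to loop groups. Symplectic reduction at coadjoint orbits of the loop group produces the moduli spaces of flat connections on a surface \cite{MW}. Unlike the orbits themselves, these spaces are not homogeneous, and the toric degenerations used in \cite{HP,FLP} do not apply to them directly.

Fix $r\geq2$, $g\geq2$ and $s\geq1$. The conjugacy classes of $SU(r)$ are indexed by the {\bf alcove}
$$\{\lambda\in\R^r:\ \lambda_1\geq\cdots\geq\lambda_r\geq\lambda_1-1,\ \textstyle\sum\lambda_i=0\},$$
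where $\lambda$ corresponds to the class $\mathcal C_\lambda$ with eigenvalues $e^{2\pi\sqrt{-1}\lambda_i}$. The pairings of $\lambda$ with the simple affine coroots are the {\bf gaps}
$$a_0(\lambda)=1-\lambda_1+\lambda_r,\qquad a_i(\lambda)=\lambda_i-\lambda_{i+1}\quad(0<i<r).$$
They are nonnegative and add up to $1$. The class is {\bf regular} if all its gaps are positive. For a tuple $\boldsymbol\lambda=(\lambda^1,\ldots,\lambda^s)$ in the alcove, put
$$M=\Big\{(A,B,c)\in SU(r)^{2g}\times\prod_j\mathcal C_{\lambda^j}:\ \prod_k[A_k,B_k]\prod_jc_j=1\Big\}\Big/SU(r).$$
We call $\boldsymbol\lambda$ {\bf generic} if all points of $M$ are irreducible representations. In that case $M$ is a closed manifold. It carries the {\bf Atiyah--Bott--Goldman form} $\omega$, which we normalize to have level one. Define
$$J_j=\{i:\ a_i(\lambda^j)>0\},\qquad\bJ=J_1\times\cdots\times J_s,$$
$$a(\boldsymbol\lambda)=\min_j\min_{i\in J_j}a_i(\lambda^j),\qquad
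e(\boldsymbol\lambda)=\min_{\bi\in\bJ}\operatorname{dist}(i_1+\cdots+i_s,\ r\Z).$$
Every positive affine coroot is a sum of simple ones, so $a(\boldsymbol\lambda)$ is the minimum displayed in the abstract. Our main result is the following.

\begin{theorem}\label{main}
Let $g\geq2$ and let $\boldsymbol\lambda$ be generic. Assume that $e(\boldsymbol\lambda)=0$ or that $g\geq(2r-1)e(\boldsymbol\lambda)+r$. Then
$$w(M,\omega)=a(\boldsymbol\lambda).$$
For any complex structure on the surface, $a(\boldsymbol\lambda)$ is also the Seshadri constant of $[\omega]$ at a general point of $M$.
\end{theorem}

If one class is regular then $e(\boldsymbol\lambda)=0$, so the theorem holds for all $r$ and all $g\geq2$. One always has $e(\boldsymbol\lambda)\leq r/2$, so it holds for all generic $\boldsymbol\lambda$ once $g\geq r^2+r/2$. A single central holonomy gives the spaces of Atiyah and Bott \cite{AB}.

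\begin{corollary}\label{closed}
Let $r,d$ be coprime. Let $M(r,d)$ be the moduli space of stable bundles of rank $r$ with fixed determinant of degree $d$ on a curve of genus $g$, and let $\Theta$ be the ample generator of its Picard group. Suppose $g\geq r^2+r/2$, or $d\equiv\pm1\pmod r$ and $g\geq3r-1$. Then every K\"ahler form in the class $c_1(\Theta)$ has Gromov width $r$, and the Seshadri constant of $\Theta$ at a general point is $r$.
\end{corollary}

Theorem \ref{main} confirms, for these spaces, the expectation attributed to Biran in \cite{HP} that balls are obstructed only by holomorphic curves. In particular every integral multiple of $\omega$ has width at least one. Kaveh \cite{Ka} proved this last bound for very ample classes.

The closest earlier computation for moduli spaces that we know is that of Mandini and Pabiniak for polygon spaces \cite{MaP}, an additive, genus zero, rank two analogue. We know of no computation for flat connections of higher rank. Comparing Seshadri constants with rational curves is a standard strategy; see \cite{BS,Ito} for recent toric and Bott--Samelson cases. What is new here is the Seshadri bound.

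We outline its proof. The class $[\omega]$ is a convex combination of the discriminant classes of the vector bundles in a parabolic chain. We show that a nonconstant family of bundles passing $m$ times through a general bundle has discriminant at least $m$. The divisors that prove this come from line subsheaves of the general bundle. These subsheaves form a complete intersection of ample divisors in a projective bundle over the Jacobian, and Kodaira vanishing shows that they detect every deformation. The same argument shows that the theta map is generically finite for every curve of genus at least three (Corollary \ref{thetamap}).

{\bf Organization.} Section \ref{tools} collects the tools. Section \ref{proof} proves the theorem and ends with the cases that we do not reach.

\section{Tools}\label{tools}

\subsection{Using curves to bound the Gromov width.}
Let $X$ be a projective manifold with a K\"ahler form $\omega$ whose class is a real combination of divisor classes. The {\bf Seshadri constant} at $x\in X$ is
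$$\varepsilon(x)=\inf_{\Gamma\ni x}\frac{\int_\Gamma\omega}{\mult_x\Gamma},$$
the infimum being taken over irreducible curves.

\begin{proposition}\label{bounds}
\emph{(a)} \cite[Corollary 2.1.D]{MP} We have $w(X,\omega)\geq\varepsilon(x)$ for every $x$.

\emph{(b)} \emph{(Gromov, Koll\'ar, Ruan; see \cite[Theorem 1.1]{BCF}.)} If a general point of $X$ lies on a rational curve of area at most $a$, then $w(X,\omega)\leq a$.
\end{proposition}

Part (a) needs no rationality. Let $\sigma$ be the blow-up at $x$, with exceptional divisor $F$. By Kleiman's theorem $\sigma^*[\omega]-t[F]$ is ample, hence K\"ahler, for $0<t<\varepsilon(x)$. This is the hypothesis of \cite{MP}. For (b), note that a rational curve of least area through a very general point is minimal in the sense of \cite{BCF}.

\subsection{Families of bundles and theta divisors.}
Let $C$ be a smooth projective curve of genus $g$, with canonical bundle $K_C$. For bundles on $C$, write $\mu$ for the slope and $\chi(G,E)=\chi(G^*\otimes E)$.

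A {\bf family} is a rank $r$ vector bundle $\E$ on $C\times B$, where $B$ is a smooth projective curve, such that the bundles $\E_b=\E|_{C\times b}$ all have the same determinant. Let $\pi\colon C\times B\to B$ be the projection. Let $\mu_B(\E)$ be the slope of $\E_p=\E|_{p\times B}$, which does not depend on $p\in C$. The {\bf discriminant} is
$$\delta(\E)=\frac{c_1(\E)^2}{2r}-\ch_2(\E).$$
It is unchanged by dualizing and by tensoring with line bundles. Riemann--Roch gives, for a bundle $G$ on $C$,
\begin{equation}\label{grr}
\deg R\pi_*(G^*\otimes\E)=-\rk(G)\,\delta(\E)+\chi(G,\E_b)\,\mu_B(\E).
\end{equation}
If $\E'$ is the kernel of a surjection from $\E$ to a vector bundle $R$ on one of the curves $p\times B$ or $C\times b$, then
\begin{align}
\delta(\E')-\delta(\E)&=\rk(R)\,(\mu(R)-\mu_B(\E))&&\text{for $R$ on }p\times B,\label{hor}\\
\delta(\E')-\delta(\E)&=\rk(R)\,(\mu(R)-\mu(\E_b))&&\text{for $R$ on }C\times b.\label{ver}
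\end{align}

\begin{lemma}\label{positive}
\emph{(a)} If some $\E_b$ is semistable, then $\delta(\E)\geq0$.

\emph{(b)} Suppose $\E$ and $\E'$ are isomorphic over a dense open set $B'\subset B$, and every $\E'_b$ is semistable. Then $\delta(\E)\geq\delta(\E')$.
\end{lemma}

\begin{proof}
By Faltings \cite{Fa}, for a semistable bundle $F$ there is a bundle $G\neq0$ with $H^*(G^*\otimes F)=0$. If this vanishing holds for one member of $\E$, then $R^1\pi_*(G^*\otimes\E)$ is a torsion sheaf. By \eqref{grr} its length is $\rk(G)\delta(\E)$. This proves (a).

For (b), we may assume $B'\neq B$. Take $F=\bigoplus_{b\notin B'}\E'_b$. The torsion sheaf of $\E'$ is then supported in $B'$, where it agrees with that of $\E$.
\end{proof}

\subsection{Flat connections as parabolic bundles.}\label{parabolic}
Choose distinct points $p_1,\ldots,p_s\in C$. A {\bf parabolic bundle} is a collection of rank $r$ bundles $E_\bi$, indexed by $\bi\in\prod_j(J_j+r\Z)$, with the following properties. They agree away from the points $p_j$. Near $p_j$ the sheaf $E_\bi$ depends only on $i_j$, and it decreases as $i_j$ grows. Increasing $i_j$ by $r$ tensors it with $\O(-p_j)$. Finally, $\det E_\bi\cong\O(-\sum i_jp_j)$. The collection is equivalent to any single $E_\bi$ together with partial flags in its fibers at the $p_j$.

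A {\bf coupling} is a probability vector $(\kappa_\bi)_{\bi\in\bJ}$ whose $j$-th marginal is $(a_i(\lambda^j))_{i\in J_j}$ for each $j$. A subbundle $S$ induces saturated subsheaves $S_\bi\subset E_\bi$, and its parabolic slope is $\sum\kappa_\bi\mu(S_\bi)$. Stability is defined using this slope. For a family of parabolic bundles over $B$, put
\begin{equation}\label{pardeg}
\deg(\E_\bullet)=\sum_{\bi\in\bJ}\kappa_\bi\,\delta(\E_\bi).
\end{equation}
Both $\mu(S_\bi)$ and, by \eqref{hor}, $\delta(\E_\bi)$ are sums of functions of the single indices $i_j$. Hence neither the parabolic slope nor \eqref{pardeg} depends on the coupling. By \eqref{hor}, the expression \eqref{pardeg} is the degree of the usual parabolic determinant class at level one.

\begin{theorem}[\cite{MS,AB,BR,MW}]\label{MS}
For generic $\boldsymbol\lambda$, every semistable parabolic bundle is stable, and $M$ is the smooth projective moduli space of stable parabolic bundles. The form $\omega$ is K\"ahler and its class is the parabolic determinant class. Thus, if a family $\E_\bullet$ of stable parabolic bundles induces $\nu\colon B\to M$, then $\int_B\nu^*\omega=\deg(\E_\bullet)$.
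\end{theorem}

The opposite sign convention for the holonomy replaces each index $i$ by $-i$. This changes neither $a(\boldsymbol\lambda)$ nor $e(\boldsymbol\lambda)$. By Tsen's theorem, every morphism $B\to M$ is induced by a family.

For any prescribed $\bi\in\bJ$ there is a coupling with $\kappa_\bi\geq a(\boldsymbol\lambda)$. To find one, remove mass $a(\boldsymbol\lambda)$ at $i_j$ from the $j$-th marginal, and couple what is left in any way. Lemma \ref{positive}(a) therefore gives the following.

\begin{lemma}\label{onepiece}
Suppose that for some $b\in B$ all the bundles $\E_{\bi,b}$ are semistable. Then $\deg(\E_\bullet)\geq a(\boldsymbol\lambda)\,\delta(\E_\bi)\geq0$ for every $\bi$.
\end{lemma}

\subsection{Line subsheaves of a general bundle.}\label{quot}
A bundle $E$ is {\bf very stable} if it has no nonzero nilpotent map $E\to E\otimes K_C$. Such bundles form a dense open set in each rank and degree \cite{Lau}. If $E$ is very stable, so is $E^*$.

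Fix an integer $\ell$. For a bundle $F$, let $Q(F)$ be the Quot scheme of pairs $(L,\varphi)$, where $L\in\Pic^\ell(C)$ and $\varphi\colon L\to F$ is nonzero and taken up to scale. It is projective and carries a universal subsheaf $\varphi\colon\LL\to F$ on $C\times Q(F)$. For $p\in C$, put $H_p=\LL^{-1}|_{p\times Q(F)}$. Evaluation at $p$ gives a section $\varphi_p$ of $F_p\otimes H_p$.

Let $D$ be a reduced effective divisor of large degree, and write $P=Q(F(D))$. Let $\mathcal P$ be a normalized Poincar\'e bundle. Then $P$ is the bundle of lines in the vector bundle $A$ on $\Pic^\ell(C)$ with fibers $\Hom(L,F(D))$, and $H_p=\O_P(1)\otimes\mathcal P_p^{-1}$.

Embedding $F(D)$ as a subbundle of a sum of line bundles makes $A$ a subbundle of a sum of Picard bundles. The duals of Picard bundles are ample \cite{FL}, so $A^*$ is ample. Consequently {\it the $H_p$ are ample and numerically equivalent}, both on $P$ and on $Q(F)\subset P$. For $p\neq q$, the bundle $H_p\otimes H_q^{-1}$ is pulled back from a nontrivial degree zero line bundle on the Jacobian. It therefore has no cohomology on $P$.

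\begin{lemma}\label{verystable}
Let $E$ be very stable of rank $r$.

\emph{(a)} Every subsheaf $S$ of rank $0<k<r$ satisfies
$$\deg S\leq k\mu(E)-k(r-k)(g-1)/r.$$
In particular $E$ is stable.

\emph{(b)} For every $p\in C$ and every subspace $U\subset E_p$, the bundle $E_U=\ker(E\to E_p/U)$ is semistable.

\emph{(c)} The scheme $Q(E)$ is empty or smooth of pure dimension $\chi(L,E)+g-1$.
\end{lemma}

\begin{proof}
Let $S\subset E$ be a subsheaf. A nonzero map $E/S\to S\otimes K_C$ would give a nonzero nilpotent map $E\to E\otimes K_C$. By Serre duality, $\Ext^1(S,E/S)=0$. This proves (c). It also gives $\chi(S,E/S)\geq0$, which is (a).

For (b), let $c$ be the codimension of $U$, and let $S\subset E$ be a subbundle of rank $k$. Then
$$\deg(S\cap E_U)\leq\deg S-\max(0,k+c-r).$$
Since $\mu(E_U)=\mu(E)-c/r$, by (a) it suffices to check that
$$kc/r-\max(0,k+c-r)\leq k(r-k)/r.$$
If $c\leq r-k$ this is clear. Otherwise the left side equals $(r-k)(r-c)/r$, and $r-c<k$.
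\end{proof}

\begin{lemma}\label{codim}
Suppose $\chi(L,E)=-e\leq0$ for $L\in\Pic^\ell(C)$. For $E$ in a dense open set of bundles, the locus in $Q(E)$ where $\dim\Hom(L,E)\geq2$ has codimension at least two.
\end{lemma}

\begin{proof}
We may assume $E$ is very stable, so that $\dim Q(E)=g-1-e$. Suppose $\varphi$ belongs to a two-dimensional subspace $U\subset\Hom(L,E)$.

Suppose first that $U\otimes L\to E$ has rank one. Then $\varphi$ is determined by its saturation and by its zero divisor. This divisor moves in a pencil, so it has degree $k\geq2$. By Lemma \ref{verystable}(c), such $\varphi$ depend on at most $(g-1-e-rk)+k\leq\dim Q(E)-2$ parameters.

Suppose now that $U\otimes L\to E$ is injective. Then $\Ext^1(E,E)\to\Ext^1(U\otimes L,E)$ is onto. Over a versal family of bundles $E$, the space of such triples $(E,L,U)$ is therefore smooth of the expected dimension. That dimension is the dimension of the base plus $g-2(e+2)$. For $E$ in a dense open set, these $\varphi$ thus depend on at most $g-2e-3\leq\dim Q(E)-2$ parameters.
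\end{proof}

A very stable bundle $E$ of degree divisible by $r$ has a {\bf theta divisor}. It is the determinantal divisor $\{L:\Hom(L,E)\neq0\}$ in the component of $\Pic(C)$ where $\chi(L,E)=0$. For a fixed determinant these divisors lie in one linear system, and the resulting rational map on the moduli space is the {\bf theta map}. Beauville \cite{Be} proved that it is generically finite when $g=2$.

We call $E$ {\bf general} if it is very stable and both $E$ and $E^*$ satisfy Lemma \ref{codim} for all relevant $e<g$. When $g=2$ and $r$ divides $\deg E$, we also require $E$ to be isolated in its fiber of the theta map. These conditions hold on a dense open set and are unaffected by tensoring with a line bundle.

The stack of parabolic bundles is a flag bundle over the irreducible stack of bundles $E_\bi$. Hence, at a general point of $M$, all the $E_\bi$ are general.

\section{Proof of the main result}\label{proof}

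We first study a single general bundle $E$ of rank $r$. Fix $0\leq e\leq g-2$ and $\ell$ such that $\chi(L,E)=-e$ for $L\in\Pic^\ell(C)$. Write $Q=Q(E)$ and $P=Q(E(D))$, with $D$ as in Section \ref{quot}.

\begin{lemma}\label{lefschetz}
The scheme $Q$ is smooth and irreducible of dimension $g-1-e$. Moreover:

\emph{(a)} For $p\notin D$, the section $\varphi_p$ induces isomorphisms $E_p^*\cong H^0(P,H_p)\cong H^0(Q,H_p)$, and $H^1(P,H_p)\to H^1(Q,H_p)$ is injective.

\emph{(b)} If $\dim Q\geq2$, then $H^1(P,\O)\to H^1(Q,\O)$ is onto.
\end{lemma}

\begin{proof}
Inside $P$, the scheme $Q$ is the zero scheme of a section of
$$\mathcal R=\bigoplus_{q\in D}E(D)_q\otimes H_q.$$
This is a sum of $n=r\deg D$ ample line bundles, and $\dim P=n+g-1-e>n$. So $Q$ is nonempty. By Lemma \ref{verystable}(c) it is smooth of codimension $n$.

The Koszul complex therefore resolves the ideal sheaf $\mathcal I$ of $Q$. For a line bundle $N$, we get $H^i(\mathcal I\otimes N)=0$ as soon as
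$$H^{i+j-1}(P,\Lambda^j\mathcal R^*\otimes N)=0\qquad\text{for }1\leq j\leq n.$$
For $N=\O$, Kodaira vanishing gives this when $i\leq\dim Q$. Hence $Q$ is connected, and (b) holds. For $N=H_p$ and $i\leq1$, Kodaira vanishing handles the terms $j\geq2$. The term $j=1$ is a sum of bundles $H_p\otimes H_q^{-1}$ with $q\neq p$, and these have no cohomology.

It remains to compute $H^0(P,H_p)$. A nonzero map $\varphi_1\colon L_1\to E(D)$ with $\deg L_1=\ell+1$ defines a curve
\begin{equation}\label{curve}
\gamma\colon C\to P,\qquad y\mapsto\big(L_1(-y),\varphi_1\big),\qquad\text{with }\gamma^*H_p=\O_C(p).
\end{equation}
Every section of $\O_C(p)$ vanishes at $p$. Every point of $P$ with $\varphi_p=0$ is of the form $\gamma(p)$ for some $\varphi_1$. So every section of $H_p$ vanishes on the locus $\{\varphi_p=0\}$.

A section of $H_p$ is a map $A\to\mathcal P_p^{-1}$. By what we just showed, it factors through the surjective evaluation map $A\to E_p\otimes\mathcal P_p^{-1}$. It is thus given by a morphism from the Jacobian to $E_p^*$, which must be constant.
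\end{proof}

The next statement is the heart of the argument. It says that no nontrivial first order deformation of $E$ carries along all the subsheaves in $Q$.

\begin{proposition}\label{detect}
Assume $g-1-e\geq2$. Let $v\in H^1(C,\End E)$. Suppose that $v\cup\varphi=0$ in $H^1(C,L^{-1}\otimes E)$ for all $(L,\varphi)$ in a dense open subset of $Q$. Then $v=0$.
\end{proposition}

\begin{proof}
Let $\rho\colon C\times Q\to Q$ be the projection, and consider the class
$$c=v\cup\varphi\in H^1(C\times Q,\LL^{-1}\otimes E).$$

{\it Step 1: $c=u\cup\varphi$ for some $u\in H^1(Q,\O)$.} Represent $R\rho_*(\LL^{-1}\otimes E)$ by a map of vector bundles $A^0\to A^1$. The universal map $\varphi$ is a nowhere vanishing section of $A^0$ lying in the kernel. By Lemma \ref{codim}, the induced map $A^0/\O\to A^1$ is injective on fibers outside a set of codimension two. Hence $\rho_*(\LL^{-1}\otimes E)=\O\cdot\varphi$.

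The sheaf $R^1\rho_*(\LL^{-1}\otimes E)$ has projective dimension at most one and is locally free in codimension one. It is therefore torsion free. The section of it defined by $c$ vanishes generically, so it is zero. The Leray sequence of $\rho$ now gives $u$.

{\it Step 2: $u=0$.} By Lemma \ref{lefschetz}(b), $u$ is the restriction of a class $\tilde u\in H^1(P,\O)=H^1(\Pic^\ell(C),\O)$.

Fix $p\notin D$. Since $v$ is pulled back from $C$, the class $c$ vanishes on $p\times Q$. Hence $u\cup\sigma=0$ in $H^1(Q,H_p)$ for every $\sigma\in E_p^*$. By Lemma \ref{lefschetz}(a), also $\tilde u\cup\sigma=0$ in $H^1(P,H_p)$.

Choose a curve \eqref{curve} with $\varphi_1(p)\neq0$, and choose $\sigma$ that does not kill the image of $\varphi_1(p)$. Then $\gamma^*\sigma$ is a nonzero section of $\O_C(p)$. So $\gamma^*\tilde u$ lies in the kernel of $H^1(\O_C)\to H^1(\O_C(p))$. Equivalently, it annihilates $H^0(K_C(-p))$.

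The composite $C\to\Pic^\ell(C)$ is an Abel--Jacobi map up to sign. Hence $\gamma^*$ is an isomorphism on $H^1(\O)$, and it does not depend on $\varphi_1$. Since $g\geq2$, the hyperplanes $H^0(K_C(-p))$ with $p\notin D$ span $H^0(K_C)$. Therefore $\tilde u=0$, and so $c=0$.

{\it Step 3.} The divisor $D$ can be chosen to avoid any given point of $C$. By Lemma \ref{lefschetz}(a), the map $\varphi$ thus identifies $E^*$ with the direct image of $\LL^{-1}$ on $C$. The Leray sequence of $C\times Q\to C$ then shows that $v\mapsto v\cup\varphi$ is injective on $H^1(C,E^*\otimes E)$. Since $c=0$, we get $v=0$.
\end{proof}

Let $V=\{L\in\Pic^\ell(C):\Hom(L,E)\neq0\}$. By Lemmas \ref{codim} and \ref{lefschetz}, the map $Q\to V$ is birational. So $V$ is irreducible of dimension $g-1-e$.

\begin{corollary}\label{separate}
Assume $g-1-e\geq2$ or $(g,e)=(2,0)$. Let $\E$ be a family with $\E_{b_0}\cong E$ for some $b_0$, and with $\E_b\not\cong E$ for general $b$. Then $\Hom(L,\E_b)=0$ for general $(L,b)\in V\times B$.
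\end{corollary}

\begin{proof}
Otherwise, by semicontinuity, $\Hom(L,\E_b)\neq0$ for all $(L,b)\in V\times B$.

Suppose first that $g=2$. Where $Q\to V$ has a single point as fiber, it is an isomorphism onto the theta divisor of $E$. So this divisor is reduced, and it is contained in the theta divisor of $\E_b$ for $b$ near $b_0$. The two divisors are linearly equivalent, hence equal. This contradicts the fact that $E$ is isolated in its fiber of the theta map.

Now let $g-1-e\geq2$, and let $t$ be a local coordinate at $b_0$. Since $E$ is stable and the family is not constant, there is a largest $k\geq1$ such that $\E$ is trivial modulo $t^k$. Modulo $t^{k+1}$ the family is given by a cocycle $1+t^kv$, with $0\neq v\in H^1(\End E)$.

Take $L\in V$ with $\Hom(L,E)=\C\varphi$. The sheaf $\pi_*(L^{-1}\otimes\E)$ is nonzero and locally free, and its fiber at $b_0$ injects into $\C\varphi$. Hence $\varphi$ extends to a neighborhood of $b_0$. After multiplying by a unit, we may assume the extension equals $\varphi$ modulo $t^k$. Its existence modulo $t^{k+1}$ then means that $v\cup\varphi=0$. This holds for general $(L,\varphi)\in Q$, contradicting Proposition \ref{detect}.
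\end{proof}

Taking $e=0$, we see that no curve through a general bundle is contracted by the theta map.

\begin{corollary}\label{thetamap}
For every curve of genus $g\geq3$ and every rank, the theta map is generically finite.
\end{corollary}

For general curves of genus large compared with $r$, generic injectivity is known \cite{BV,HH}.

When $e>0$ we need one more dimension count. Imposing zeros on a family of subsheaves is a familiar device; compare \cite{PR}.

\begin{lemma}\label{avoid}
Let $F$ be very stable of rank $r$, with $\chi(L,F)=-e<0$ for $L\in\Pic^\ell(C)$. Assume $g\geq(2r-1)e+r$. For every nonzero subbundle $F_0\subset F$, the set
$$\{L\in\Pic^\ell(C):\ \Hom(F/F_0,L\otimes K_C)\neq0\}$$
has dimension less than $g-1-e$.
\end{lemma}

\begin{proof}
Put $S=(F/F_0)^*\subset F^*$, a subbundle of rank at most $r-1$. Put $N=(L\otimes K_C)^{-1}$, so that $\chi(N,F^*)=e$. If the lemma fails, the Quot scheme of such subsheaves $N\subset S$ has dimension at least $g-1-e$.

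Require $N\to S$ to vanish at $k=2e+1$ fixed distinct points. This amounts to the vanishing of at most $(r-1)k$ sections of ample line bundles. By hypothesis $g-1-e-(r-1)k\geq0$, so we obtain a nonempty locus of at least this dimension.

That locus injects into the Quot scheme of invertible subsheaves of $F^*$ of degree $\deg N+k$. By Lemma \ref{verystable}(c), the latter has dimension $g-1+e-rk$. Comparing the two dimensions gives $k\leq2e$, a contradiction.
\end{proof}

\begin{theorem}\label{mult}
Let $E$ be general of rank $r$, and let $e=\operatorname{dist}(\deg E,r\Z)$. Assume that $e=0$ or $g\geq(2r-1)e+r$. Let $\E$ be a family with $\E_b\not\cong E$ for general $b$. Suppose that $\E|_{C\times Z}\cong E\boxtimes\O_Z$ for an effective divisor $Z\subset B$ of degree $m\geq1$. Then $\delta(\E)\geq m$.
\end{theorem}

\begin{proof}
Dualizing if necessary, we may assume $\deg E\equiv-e\pmod r$. Choose $\ell$ with $\chi(L,E)=-e$ for $L\in\Pic^\ell(C)$. The hypotheses of Corollary \ref{separate} then hold.

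Take the relative Harder--Narasimhan filtration of $\E$ over $C$ \cite[Theorem 2.3.2]{HuL}. Its first step is a nonzero saturated subsheaf $\K\subset\E$. For general $p\in C$, the restriction $\K_p\subset\E_p$ is a semistable subbundle on $B$ with $\mu(\K_p)\geq\mu_B(\E)$.

Choose $b\in B$ general. Then $\E_b$ is very stable and $\K_b\subset\E_b$ is a subbundle. Recall that $\dim V=g-1-e$. By Corollary \ref{separate}, and by Lemma \ref{avoid} if $e>0$, we can choose $L\in V$ with
\begin{equation}\label{choice}
\Hom(L,\E_b)=0\qquad\text{and}\qquad\Hom(\E_b/\K_b,L\otimes K_C)=0.
\end{equation}
(When $e=0$ the second condition follows from the first by Serre duality.)

Then $\pi_*(L^{-1}\otimes\E)=0$, and $\mathcal T=R^1\pi_*(L^{-1}\otimes\E)$ has rank $e$. Let $\tau$ be the length of the torsion of $\mathcal T$. By relative duality, the dual of $\mathcal T$ is the rank $e$ bundle
$$\W=\pi_*(\E^*\otimes L\otimes K_C).$$
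Formula \eqref{grr} now reads
\begin{equation}\label{key}
\delta(\E)=\tau-\deg\W-e\,\mu_B(\E).
\end{equation}

{\it We have $\tau\geq m$.} The formation of $\mathcal T$ commutes with base change. So $\mathcal T|_Z$ is free over $\O_Z$ of rank $h^1(L^{-1}\otimes E)$, and this rank is at least $e+1$ because $L\in V$. Since $\mathcal T$ has rank $e$, its torsion at each point of $Z$ has length at least the multiplicity of that point in $Z$.

{\it We have $\deg\W\leq-e\,\mu_B(\E)$.} By \eqref{choice}, the fiber $\W_b=\Hom(\E_b,L\otimes K_C)$ injects into $\Hom(\K_b,L\otimes K_C)$. Restrict to $\K$ and evaluate at sufficiently many general points $q_1,\ldots,q_n\in C$. We obtain a map
$$\W\longrightarrow\K_{q_1}^*\oplus\cdots\oplus\K_{q_n}^*$$
that is injective at $b$, hence injective as a map of sheaves. The target is semistable of slope at most $-\mu_B(\E)$, which gives the claim.

Substituting the two claims in \eqref{key} finishes the proof.
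\end{proof}

We turn to the curves that give the upper bound. They are the Hecke curves of Narasimhan and Ramanan \cite{NR} and their parabolic variants.

\begin{proposition}\label{rational}
Under the hypotheses of Theorem \ref{main}, a general point $x\in M$ lies on a rational curve of area at most $a(\boldsymbol\lambda)$.
\end{proposition}

\begin{proof}
Let $E_\bullet$ represent $x$. Choose $j$ and $i$ with $a_i(\lambda^j)=a(\boldsymbol\lambda)$. We first construct a nonconstant family over $\P^1$ through $x$ of degree $a(\boldsymbol\lambda)$.

Suppose $|J_j|\geq2$, and let $i^-<i<i^+$ be the neighbors of $i$ in $J_j+r\Z$. The $i$-th lattice at $p_j$ is a subspace of the quotient of the $i^-$-th lattice by the $i^+$-th. Move this subspace along a line in the Grassmannian, and keep the lattices in the other residue classes fixed. By \eqref{hor}, $\delta(\E_\bi)$ equals $1$ if $i_j=i$ and equals $0$ otherwise. So $\deg(\E_\bullet)=a(\boldsymbol\lambda)$. The members of the family are pairwise nonisomorphic, because the bundles $E_\bi$ with $i_j=i^-$ are simple.

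Suppose $|J_j|=1$. Then $a(\boldsymbol\lambda)=1$, all the classes are central, and $x$ is a single general bundle $E$. Genericity forces $e(\boldsymbol\lambda)>0$, so $g\geq3$. Choose bundles $E^-\subset E\subset E^+$ such that each inclusion has colength one and $E^+/E^-$ is a two-dimensional vector space at $p_j$. The bundles strictly between $E^-$ and $E^+$ form a family over $\P^1$ with $\delta=1$.

If this family were generically constant, there would be two independent maps $E\to E^+$. Their pencil has determinant in the one-dimensional space $H^0(\O(p_j))$. So some nonzero member has rank $0<k<r$. Its image $I$ is a quotient of $E$, and $I\cap E$ has colength at most one in $I$. Applying Lemma \ref{verystable}(a) to the kernel and to $I\cap E$ gives $2k(r-k)(g-1)\leq r$. This is false for $g\geq3$.

In either case, finitely many members of the family may be unstable. We remove them as Langton does \cite{La}. If the member over $b$ has a quotient of smaller parabolic slope, replace $\E_\bullet$ by the kernel of the map to that quotient. By \eqref{ver}, this lowers $\deg(\E_\bullet)$ by a positive amount. The possible amounts lie in finitely many cosets of $\Z$, so they are bounded away from zero. By Lemma \ref{onepiece}, the degree never becomes negative. Hence the process stops. It yields a nonconstant morphism $\P^1\to M$ through $x$ of area at most $a(\boldsymbol\lambda)$.
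\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{main}]
Let $x\in M$ be general, and let $\Gamma\subset M$ be an irreducible curve of multiplicity $m$ at $x$. We claim that
\begin{equation}\label{seshadri}
\int_\Gamma\omega\geq a(\boldsymbol\lambda)\,m.
\end{equation}
Let $B$ be the normalization of $\Gamma$, and let $\E_\bullet$ be a family inducing $B\to M$. The scheme-theoretic preimage $Z\subset B$ of $x$ has degree $m$, and $\E_\bullet$ is constant over $Z$. By Theorem \ref{MS} and Lemma \ref{onepiece}, it suffices to find one index $\bi$ with $\delta(\E_\bi)\geq m$.

Choose $\bi^*\in\bJ$ attaining the minimum in the definition of $e(\boldsymbol\lambda)$. Put $\E=\E_{\bi^*}$, and let $E$ be its fiber at the points of $Z$. Then $E$ is general and $\operatorname{dist}(\deg E,r\Z)=e(\boldsymbol\lambda)$. If $\E_b\not\cong E$ for general $b$, then Theorem \ref{mult} gives $\delta(\E)\geq m$, as required.

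Otherwise $\E$ is isomorphic to $E$, up to a line bundle pulled back from the base, over an open set $B^\circ\supset Z$. The parabolic structure then defines morphisms from $B^\circ$ to Grassmannians of subspaces of the spaces $E_{p_j}$. They extend to $B$, and they are constant on the scheme $Z$.

Since $B\to M$ is not constant, one of these morphisms, say $f$, is not constant. It corresponds to an index $\bi$ that differs from $\bi^*$ only in the $j$-th place. There is a Pl\"ucker hyperplane containing $f(Z)$ but not $f(B)$, so $\deg f\geq m$.

Let $R$ be the pullback under $f$ of the universal quotient bundle, placed on $p_j\times B$, and put
$$\E'=\ker(E\boxtimes\O_B\to R).$$
By \eqref{hor}, $\delta(\E')=\deg f$. By Lemma \ref{verystable}(b), every member of $\E'$ is semistable. The families $\E'$ and $\E_\bi$ are isomorphic over a dense open subset of $B$. Lemma \ref{positive}(b) therefore gives $\delta(\E_\bi)\geq\deg f\geq m$. This proves \eqref{seshadri}.

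Thus $\varepsilon(x)\geq a(\boldsymbol\lambda)$. By Propositions \ref{bounds} and \ref{rational},
$$a(\boldsymbol\lambda)\leq\varepsilon(x)\leq w(M,\omega)\leq a(\boldsymbol\lambda).\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
Take one puncture with central holonomy. Then $a(\boldsymbol\lambda)=1$ and $e(\boldsymbol\lambda)=\operatorname{dist}(d,r\Z)$. By \cite{DN}, $\Theta$ is the inverse determinant of the cohomology of $G^*\otimes\E$, where $G$ has rank $r$ and $\chi(G,E)=0$. So $c_1(\Theta)=r[\omega]$ by \eqref{grr}. Cohomologous K\"ahler forms are symplectomorphic by Moser's theorem, and Theorem \ref{main} applies.
\end{proof}

\subsection{Further comments}
The upper semicontinuity problem raised in \cite{HP} does not arise here, since \eqref{seshadri} holds directly for real weights. If $k[\omega]$ is integral, then the width of $k\omega$ is the area of a sphere. It is therefore a positive integer, as predicted by Biran's conjecture \cite{Bi}. We do not prove that conjecture for general integral symplectic manifolds, or for general projective manifolds.

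Two cases of the present problem also remain open. The first is $e(\boldsymbol\lambda)>0$ in small genus. Our genus bound comes from Lemma \ref{avoid} and is unlikely to be sharp. The second is the case of the other compact simple groups. There we expect the formula in the abstract to hold on the smooth locus, at least in large genus, but we have not proved it.

\begin{thebibliography}{AHLL}
\bibitem[AB]{AB} M. Atiyah and R. Bott, The Yang--Mills equations over Riemann surfaces, Philos. Trans. Roy. Soc. London A 308 (1983).
\bibitem[AHLL]{AHLL} A. Alekseev, B. Hoffman, J. Lane and Y. Li, Action-angle coordinates on coadjoint orbits and multiplicity free spaces from partial tropicalization, Adv. Math. 414 (2023).
\bibitem[Be]{Be} A. Beauville, Vector bundles and theta functions on curves of genus 2 and 3, Amer. J. Math. 128 (2006).
\bibitem[Bi]{Bi} P. Biran, From symplectic packing to algebraic geometry and back, European Congress of Mathematics (Barcelona, 2000), Vol. II.
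\bibitem[BR]{BR} I. Biswas and N. Raghavendra, Determinants of parabolic bundles on Riemann surfaces, Proc. Indian Acad. Sci. Math. Sci. 103 (1993).
\bibitem[BCF]{BCF} N. C. Bonala and S. Cupit-Foutou, A note on the Gromov width of toric manifolds, 2024.
\bibitem[BS]{BS} N. C. Bonala and Y. Singh, The Gromov width of generalized Bott--Samelson manifolds, arXiv:2608.04544.
\bibitem[BV]{BV} S. Brivio and A. Verra, Pl\"ucker forms and the theta map, Amer. J. Math. 134 (2012).
\bibitem[Ca]{Ca} A. Caviedes Castro, Upper bound for the Gromov width of coadjoint orbits of compact Lie groups, J. Lie Theory 26 (2016).
\bibitem[DN]{DN} J.-M. Drezet and M. S. Narasimhan, Groupe de Picard des vari\'et\'es de modules de fibr\'es semi-stables sur les courbes alg\'ebriques, Invent. Math. 97 (1989).
\bibitem[Fa]{Fa} G. Faltings, Stable $G$-bundles and projective connections, J. Algebraic Geom. 2 (1993).
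\bibitem[FLP]{FLP} X. Fang, P. Littelmann and M. Pabiniak, Simplices in Newton--Okounkov bodies and the Gromov width of coadjoint orbits, Bull. London Math. Soc. 50 (2018).
\bibitem[FL]{FL} W. Fulton and R. Lazarsfeld, On the connectedness of degeneracy loci and special divisors, Acta Math. 146 (1981).
\bibitem[HP]{HP} I. Halacheva and M. Pabiniak, The Gromov width of coadjoint orbits of the symplectic group, arXiv:1601.02825.
\bibitem[HH]{HH} G. Hitching and M. Hoff, Tangent cones to generalised theta divisors and generic injectivity of the theta map, Compos. Math. 153 (2017).
\bibitem[HL]{HL} B. Hoffman and J. Lane, Stratified gradient Hamiltonian vector fields and collective integrable systems, arXiv:2008.13656.
\bibitem[HuL]{HuL} D. Huybrechts and M. Lehn, The geometry of moduli spaces of sheaves, 2nd ed., Cambridge University Press, 2010.
\bibitem[It]{Ito} A. Ito, Seshadri constants and Gromov widths of toric varieties associated with generalized permutohedra, arXiv:2606.06816.
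\bibitem[KT]{KT} Y. Karshon and S. Tolman, The Gromov width of complex Grassmannians, Algebr. Geom. Topol. 5 (2005).
\bibitem[Ka]{Ka} K. Kaveh, Toric degenerations and symplectic geometry of smooth projective varieties, J. London Math. Soc. 99 (2019).
\bibitem[La]{La} S. Langton, Valuative criteria for families of vector bundles on algebraic varieties, Ann. of Math. 101 (1975).
\bibitem[Lau]{Lau} G. Laumon, Un analogue global du c\^one nilpotent, Duke Math. J. 57 (1988).
\bibitem[MaP]{MaP} A. Mandini and M. Pabiniak, On the Gromov width of polygon spaces, Transform. Groups 23 (2018).
\bibitem[MP]{MP} D. McDuff and L. Polterovich, Symplectic packings and algebraic geometry, Invent. Math. 115 (1994).
\bibitem[MS]{MS} V. Mehta and C. S. Seshadri, Moduli of vector bundles on curves with parabolic structures, Math. Ann. 248 (1980).
\bibitem[MW]{MW} E. Meinrenken and C. Woodward, Hamiltonian loop group actions and Verlinde factorization, J. Differential Geom. 50 (1998).
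\bibitem[NR]{NR} M. S. Narasimhan and S. Ramanan, Geometry of Hecke cycles I, in: C. P. Ramanujam, a tribute, Springer, 1978.
\bibitem[PR]{PR} M. Popa and M. Roth, Stable maps and Quot schemes, Invent. Math. 152 (2003).
\end{thebibliography}

\end{document}
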